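# From rigid spheres to the Vlasov–Stokes equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the kinetic Vlasov–Stokes equation from the exact dynamics of $N$ rigid spheres with inertia in a Stokes fluid. The initial states are independent, and there is no cutoff, noise or separation hypothesis. For densities with two-sided Gaussian bounds, the limit holds on every finite time interval. The starting point is the mesoscale method of Maz'ya, Movchan and Nieves.

## 1. The problem and the result

Consider $N$ spheres $B_i=B(X_i,R)$ of mass $1/N$ and radius $R=1/(6\pi N)$. The fluid velocity $u_N\in\dot H^1(\mathbb R^3)$ satisfies
$$-\Delta u_N+\nabla p_N=0,\quad \operatorname{div}u_N=0\ \text{ outside the spheres},\qquad u_N=V_i+\Omega_i\times(x-X_i)\ \text{ in }B_i .$$
Let $F_i$ and $\mathcal T_i$ be the force and torque exerted by $B_i$ on the fluid, and let $g$ be gravity. Newton's laws are
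$$\dot X_i=V_i,\qquad \dot V_i=g-NF_i,\qquad \dot\Omega_i=-\frac{5N}{2R^2}\mathcal T_i. \tag{1.1}$$
For initially disjoint spheres the solution is global [HiS]. The expected limit is the Vlasov–Stokes system
$$\partial_tf+v\cdot\nabla_xf+\operatorname{div}_v\big((g+u-v)f\big)=0,\qquad -\Delta u+\nabla p=\int(v-u)f\,dv,\quad \operatorname{div}u=0. \tag{1.2}$$

### Previous results

Höfer and Schubert [HS1] wrote that deriving (1.2) from (1.1) "seems out of reach". In August 2026, Eden and Höfer [EH] still described the available results as preliminary. The two strongest results I know concern non-rotating spheres.

* Höfer and Schubert [HS2] give a perturbative derivation for well-separated particles whose inertia vanishes as $N\to\infty$.
* Höfer, Mecherbet and Schubert [HMS] allow fixed inertia. They require monokinetic data $V_i=w_0(X_i)$, a separation condition and a short time.

For prescribed particle states, the fluid equation was derived in [DGR, CH]. Other derivations start from mollified stochastic particles [GOPR] or from Boltzmann equations [LX]. The mean-field theorems [HJ, LP, Gr, BDJ] concern explicit pair forces.

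In [HS2, HMS], all distances remain much larger than $R$. This cannot be expected for kinetic data, where the number of encounters at distance $O(R)$ is of order $N^2R^2\approx1$. Lubrication forces in such an encounter change velocities by order one, and each deflection could cause further ones.

### The new result

Let $f_0$ be a probability density on $\mathbb R^6$ with $f_0(z)\le Ce^{-|z|^2/C}$. By [HS2, Theorem 2.1], a bounded probability density with a velocity moment of order greater than 9 generates a unique global weak solution of (1.2), with $u\in L^\infty(0,T;W^{1,\infty})$ for all $T$.

Let the initial states $z_i=(X_i,V_i)(0)$ be independent with law $f_0$, and let $\Omega_i(0)=0$. Write $Z_i=(X_i,V_i)$ and $f_N=N^{-1}\sum\delta_{Z_i}$. Let $\bar Z_i=(Y_i,W_i)$ be the characteristic of (1.2) starting at $z_i$.

**Theorem.** *Let $T<\infty$, and assume one of the following:*

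* **(A)** $f_0(z)\ge C^{-1}e^{-C|z|^2}$;
* **(B)** $T^2\|\nabla u\|_{L^\infty((0,T)\times\mathbb R^3)}<\pi^2$.

*For every $\alpha>0$ there is $K$ such that, for every $\varepsilon>0$ and all large $N$, the following holds with probability at least $1-\alpha$. The spheres are disjoint and have speeds at most $\log^2N$ on $[0,T]$, and*
$$\sup_{t\le T}|Z_i(t)-\bar Z_i(t)|\le N^{-1/2+\varepsilon}\quad\text{for all but at most $2K$ indices } i .$$
*Consequently, with probability tending to one,*
$$\sup_{t\le T}\mathcal W_2(f_N(t),f(t))\le C\,\mathcal W_2(f_N(0),f_0)+N^{-1/2+\varepsilon}.$$
*Moreover, $u_N-u\to0$ in probability, uniformly over $t\le T$ and over points at distance at least $N^{-1/2}$ from all centres.*

Thus Maxwellian-type data are covered for all times. Every bounded density with Gaussian decay is covered for a positive time. I do not treat compactly supported data beyond the time allowed by (B).

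### Method

The idea of [MMN] is to superpose single-body fields whose coefficients solve an algebraic system. The mean value theorem turns the interaction matrix into a positive form minus a diagonal term. In Section 3 this gives pointwise control of the exact forces, even when some spheres nearly touch.

Section 4 solves one collision. Sections 5 and 6 control the dynamics while all collisions are generic. Sections 7 and 8 show that incoming states remain random on a scale much finer than $R$, which excludes a cascade of collisions.

Comparison with independent characteristics, and sorting encounters by distance and relative speed, follow [LP, Gr].

## 2. Notation and typical data

We fix $K\ge2$, then take $\varepsilon$ small, then take $N$ large.

* $A\lesssim B$ means $A\le CB$, where $C$ depends on $f_0,g,T$ but **not on $K$**.
* $A\prec B$ means $A\le N^{C\varepsilon}B$, where $C$ depends only on $K$.

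Put $\omega_i=R\Omega_i$, $\nu_i=1+|z_i|$, $X_{ij}=X_i-X_j$, and
$$L=\log^2N,\quad \rho=N^{-1/2+\varepsilon},\quad \ell=N^{-3/5},\quad \gamma=\tfrac1{100},\quad \eta_k=N^{-1/2-(4-k)\gamma/16}\quad(0\le k\le3).$$

**Encounters.** For two phase-space paths, let $b(\cdot,\cdot)$ be their minimal spatial distance on $[0,T]$. Let $D(\cdot,\cdot)$ be the distance between their initial states. Thus $b\le D$.

The spatial difference $y$ of two characteristics solves $\ddot y+\dot y=B(t)y$ with $|B|\le\|\nabla u\|_\infty$. Hence $|y|+|\dot y|\approx D$ and $|\ddot y|\lesssim D$. So $[0,T]$ splits into $O(1)$ intervals, on each of which either $|y|\gtrsim D$ or one component of $y$ is monotone with speed $\gtrsim D$. For paths within $O(\rho)$ of these characteristics, with $D\gg\rho$ and $|y|\ge b\ge R$, it follows that
$$|\{t:|y|\le s\}|\lesssim \frac sD,\qquad \int\frac{dt}{|y|}\prec\frac1D,\qquad \int\frac{dt}{|y|^2}\lesssim\frac1{bD}. \tag{2.1}$$
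Sampling time with step $s/d$ and using the Jacobian $e^{-3t}$ of the flow gives, relative to a fixed characteristic,
$$\big|\{\text{initial states with } b\le s,\ D\le d\}\big|\lesssim s^2d^4. \tag{2.2}$$
Fix $c_0>0$ such that $y(s)=0$ implies $|\dot y(t)-\dot y(s)|\le|\dot y(s)|/4$ for $|t-s|\le3c_0$.

**The kernel.** Let $\Phi(x)=(8\pi|x|)^{-1}(I+x\otimes x/|x|^2)$ be the Oseen tensor. Choose a radial $\chi\in C_c^\infty(B_{1/2})$ with $\int\chi=1$ and $\int|x|^2\chi=0$. Set $\Phi_\rho=\Phi*\chi_\rho*\chi_\rho$, where $\chi_\rho=\rho^{-3}\chi(\cdot/\rho)$.

The kernel $\Phi_\rho$ is positive semidefinite, and $|\nabla^k\Phi_\rho|\lesssim(|x|+\rho)^{-1-k}$. By the mean value formula for biharmonic functions, $\Phi_\rho=\Phi$ for $|x|\ge\rho$. Put $\bar a_j=W_j-u(t,Y_j)$.

**Lemma 1.** *On an event $\mathcal G_0$ of probability $1-O(N^{-10})$, we have $\max\nu_j\le\log N$ and $\sum\nu_j\lesssim N$. Moreover, uniformly in $t$, $x$, $s,d\ge\rho$ and characteristics $\Gamma$ with $|\Gamma(0)|\le N$,*
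$$\sum_{|Y_j-x|\le s}\nu_j\lesssim Ns^3+\log^3N,\qquad \#\{j:b(\Gamma,\bar Z_j)\le s,\ D(\Gamma,\bar Z_j)\le d\}\lesssim L+Ns^2d^4,$$
$$\Big|\frac1N\sum_j\Phi_\rho(x-Y_j)\bar a_j-u(t,x)\Big|\le N^{-1/2+\varepsilon/2}.$$

*Proof.* The density $f(t)$ has a Gaussian upper bound. For fixed parameters, apply Bernstein's inequality, using (2.2) for the count. In the last sum, the terms have bounded variance, size $O(\rho^{-1}\log N)$ and bias $O(\rho^2)$. Then take a union bound over a net of polynomial size. The region $|x|>N$ is immediate.

The net requires time regularity of $u$. Compare $u(t,x)=\mathbb E\,\Phi(x-Y_1)\bar a_1$ at two times. For $w=u(t)-u(t')$ and $\varrho=\int f(t)\,dv$, this gives $w+\Phi*(\varrho w)=O(|t-t'|)$ uniformly. Positivity of $\Phi$ bounds $w$ by $C|t-t'|$ in $L^2(\varrho)$. Cauchy–Schwarz then gives the same bound in $L^\infty$. ∎

We work on $\mathcal G_0$. Its bounds persist, up to constants, when two particles are removed. Define
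$$k(x)=\frac1N\Big(1+\frac1{|x|+\rho}\Big),\qquad m(x)=\frac1N\Big(1+\frac1{(|x|+\rho)^2}\Big),$$
and write $k_{ij}=k(X_{ij})$ and $m_{ij}=m(X_{ij})$.

Positions are *admissible* if $|X_j-Y_j(t)|\le\rho$ for all but $2K$ indices. In that case each ball of radius $\rho$ contains at most $L^2$ centres, and dyadic summation gives
$$\sum_{|x-X_j|\le s}\nu_j\,m(x-X_j)\lesssim\min(s,1)+N^{-\varepsilon}. \tag{2.3}$$

Let $\Gamma$ stay within $O(\rho)$ of a characteristic starting at distance $O(L)$ from the origin. Put $\bar M(\Gamma,j)=[N(b+\rho)(D+\rho)]^{-1}$, with $b,D$ taken between $\Gamma$ and $\bar Z_j$. Call $j$ *near* $\Gamma$ if $b\le10\rho$. By (2.1) and dyadic summation in $b$ and $D$,
$$\sup_tk+\int m\,dt\prec\bar M,\qquad \sum_j\bar M\prec1,\qquad \sum_j\min(\bar M,\mu)^2\prec\frac1N+\mu^2,\qquad \#\{j\text{ near}\}\prec1. \tag{2.4}$$
The symmetric matrix $\bar M_{ij}=\bar M(\bar Z_i,j)$, $i\ne j$, therefore has norm $\prec1$ on every $\ell^p$.

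## 3. The mesoscale approximation

**Lemma 2.** *For any subfamily of admissible positions, let $\mathsf G_{ij}=N^{-1}\Phi_\rho(X_{ij})1_{i\ne j}$. Then*
$$\big|\big((I+\mathsf G)^{-1}-I\big)_{ij}\big|\lesssim k_{ij}.$$

*Proof.* As in [MMN, Lemma 2], $\mathsf G$ is a positive form minus its diagonal. The diagonal is $O(1/(N\rho))$, so $I+\mathsf G\ge\frac12$ for every configuration.

Split $\mathsf G$ at a small fixed distance $s$. If $(I+\mathsf G)a=V$, then (2.3) gives
$$\|a\|_\infty\le\|V\|_\infty+\tfrac12\|a\|_\infty+C_sN^{-1/2}\|a\|_2.$$
So the inverse is bounded on $\ell^\infty$, and by symmetry on $\ell^1$.

One of $|X_{il}|,|X_{lj}|$ is at least $|X_{ij}|/2$. Hence (2.3) also gives
$$\sum_{l:|X_{il}|\le s}k_{il}k_{lj}\lesssim(s+N^{-\varepsilon})k_{ij},\qquad \sum_lm_{il}m_{lj}\lesssim m_{ij}. \tag{3.1}$$
The $j$-th block column $y$ of $(I+\mathsf G)^{-1}-I$ satisfies $y_i=-\mathsf G_{ij}-(\mathsf Gy)_i$. The far part of $\mathsf Gy$ is $O(1/N)$ by the $\ell^1$ bound. By (3.1), the near part is absorbed in $\max_i|y_i|/k_{ij}$. ∎

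Let $\mathcal H$ be the space of divergence-free fields in $\dot H^1$, with $\langle w,\varphi\rangle=\int\nabla w:\nabla\varphi$. The Stokes solution with prescribed values on some spheres is the extension of least norm. The forces and torques are half the gradient of its energy with respect to the rigid velocities.

The following expansion is classical [JO], and is justified in [HK]. We include a proof because we also need (3.2).

**Lemma 3.** *Take two unit spheres with gap $h>0$ and rigid velocities $\xi=(V_1,\omega_1,V_2,\omega_2)$. Let $w$ be the Stokes solution and $\mathcal N$ the 6-neighbourhood of the centres. Uniformly in $h$,*
$$|\langle w,\varphi\rangle|\lesssim|\xi|\,\|\varphi\|_{C^2(\mathcal N)}\qquad(\varphi\in\mathcal H). \tag{3.2}$$
*For $h\ge1$ we have $\|w\|\lesssim|\xi|$. For $h\le1$, put $\Lambda=\log(1/h)$, $n=X_{12}/|X_{12}|$, $P=I-n\otimes n$, $v=V_1-V_2$ and $\varsigma=Pv-(\omega_1+\omega_2)\times n$. Then*
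$$\|w\|^2=A(h)(v\cdot n)^2+\pi\Lambda|\varsigma|^2+\tfrac{3\pi}5\Lambda|P(\omega_1-\omega_2)|^2+O(|\xi|^2), \tag{3.3}$$
*where $0\le A(h)=3\pi/(2h)+O(1+\Lambda)$.*

*Proof.* The pairing in (3.2) depends only on the values of $\varphi$ on the spheres. By cutting off vector potentials, we may assume that $\varphi$ is supported in $\mathcal N$. The case $h\ge1$ follows.

Let $h\le1$. Use coordinates $(y,x_3)$ centred in the gap $\{|y|<\frac12,\ |x_3|<H\}$, where $H=h/2+1-\sqrt{1-|y|^2}$. The average of the two rigid motions has a smooth bounded extension. The rest consists of opposite motions on the two spheres, and splits into four modes.

Put $H_0=(h+|y|^2)/2$, $\zeta=x_3/H$ and $S=(3\zeta-\zeta^3)/2$. Let $e$ be a horizontal unit vector. Extend each mode into the gap by $U=(\partial_3W,-\operatorname{div}_yW)$, with $W$ as follows.

| Motion of the upper sphere | $W$ |
|---|---|
| $e_3$ | $-Sy/2$ |
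| $e$ | $H(1+\zeta^2)e/2$ |
| $(-x_3e,\ e\cdot y)$ | $S\,[(H_0e-2(e\cdot y)y)/5-x_3^2e/2]$ |
| $e_3\times y$ | $Sx_3\,e_3\times y$ |

These fields are divergence free and have the required boundary values. Outside the gap the spheres are uniformly separated, so we extend with bounded norm and compact support. Each $U$ is bounded in $L^1$.

We have $|W|\lesssim H^{1/2}$. Each $y$-derivative costs $H^{-1/2}$, and each $x_3$-derivative costs $H^{-1}$. Moreover, $\partial_3^3W=\nabla_yp_0(y)+O(H^{-3/2})$ in all four cases:

* in the first, $\partial_3^3W=3y/(2H^3)$ is a radial gradient;
* in the third, take $p_0=-3(e\cdot y)/(5H_0^2)$;
* in the other two, take $p_0=0$.

With $p=p_0+\partial_3U_3$, we obtain $|\Delta U-\nabla p|\lesssim H^{-3/2}$. Now $\int_{\rm gap}H^2H^{-3}\lesssim1$. Poincaré's inequality across the gap therefore gives $|\langle U,\psi\rangle|\lesssim\|\psi\|$ for all $\psi\in\mathcal H$ vanishing on the spheres. So $U$ differs from the exact solution by $O(1)$ in $\mathcal H$, and by orthogonality their energies differ by $O(1)$.

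Since $\langle U,\varphi\rangle=-\int U\cdot\Delta\varphi$, this proves (3.2). It also bounds the cross terms with the average motion.

By rotation and reflection symmetry, the four modes are orthogonal in the gap. The leading energies of the first three are
$$\tfrac32\int\frac{|y|^2}{H^3}dy=\frac{6\pi}h+O(1+\Lambda),\qquad 2\int\frac{dy}H=4\pi\Lambda+O(1),$$
$$\tfrac6{25}\int\frac{|H_0e-2(e\cdot y)y|^2}{H^3}dy=\tfrac{12\pi}5\Lambda+O(1).$$
The other derivatives contribute within the stated errors, and the fourth mode has bounded energy. The amplitudes are half the relative velocities, which gives (3.3). ∎

Return to radius $R$. Put $\kappa_{ij}=R/|X_{ij}|$, $\kappa_{ii}=0$ and $H_i=\sum_j\kappa_{ij}^3$. Call a particle *paired* if another centre lies within $N^{-1+\varepsilon}$ of its centre.

**Lemma 4.** *Assume that:*

* *the spheres are disjoint and their positions are admissible;*
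* *$|V_j|+|\omega_j|\le L$ for all $j$, and $|V_j|\lesssim\nu_j$ for all but $2K$ indices;*
* *at most $N^{1/4}$ particles are paired, each with only one other.*

*Put $a_i=NF_i$, except that $a_i=0$ if another centre is closer than $3R$. Then $|a_i|\lesssim L$, and $|a_i|\lesssim1+|V_i|$ for unpaired $i$. For all $i$,*
$$a_i+\frac1N\sum_{j\ne i}\Phi(X_{ij})a_j=V_i+r_i^0,\qquad |r_i^0|\prec H_i+\sum_j\big(\kappa_{ij}H_j+\kappa_{ij}^2|\omega_j|\big). \tag{3.4}$$
*For a pair, $\dot V_i$ and $\dot\omega_i$ differ by $O(1)$ from their values for two isolated spheres. If no centre is closer than $3R$ to $X_i$, then*
$$|\dot\omega_i|\lesssim|\omega_i|+N^{3\varepsilon}\sum_j\kappa_{ij}^2. \tag{3.5}$$

*Proof.* A *cluster* $c$ is a pair or an unpaired sphere. Write $u_N=\sum u_c$, where $u_c$ is generated by the surface forces on $c$. Put $u^c=u_N-u_c$. Let $\mathsf U$ be the largest $C^2$ norm of any $u^c$ on the $6R$-neighbourhood of the centres of $c$, with lengths measured in units of $R$.

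The field $u_c$ is the isolated solution for the rigid velocities of $c$, minus the least-norm extension of $u^c|_c$. Test it against $\Phi(x-\cdot)$, smoothed near $x$, and use (3.2). At distance at least $10R$ from the centres of $c$, this gives
$$R^k|\nabla^ku_c(x)|\lesssim(L+\mathsf U)\sum_{j\in c}\Big(\frac R{|x-X_j|}\Big)^{1+k},\qquad k\le2. \tag{3.6}$$

For unpaired $j$, Faxén's laws give
$$a_j=V_j-\text{(mean of $u^j$ on $\partial B_j$)},\qquad |\dot\omega_j|\lesssim|\omega_j|+R|\nabla u^j(X_j)|.$$
After subtracting the field of a sphere translating with velocity $a_j$, the rest of $u_j$ carries no net force. With $\kappa=R/|x-X_j|$, we therefore have
$$\Big|u_j(x)-\frac1N\Phi(x-X_j)a_j\Big|\lesssim(L+\mathsf U)\kappa^3+\Big(|\omega_j|+(L+\mathsf U)\sum_l\kappa_{jl}^2\Big)\kappa^2. \tag{3.7}$$

Near a cluster, the sum of $\kappa$ over the other centres that are paired or within distance $\rho$ is $O(N^{-\varepsilon/2})$. The same holds for the sum of $\kappa^2$ over all other centres. Hence
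$$u^c(x)=\frac1N\sum_{j\notin c\text{ unpaired}}\Phi_\rho(x-X_j)a_j+O\big(N^{-\varepsilon/2}(L+\mathsf U)\big), \tag{3.8}$$
and the scaled derivatives of $u^c$ are bounded by the error term.

So the unpaired forces solve the system of Lemma 2 up to this error. That lemma gives $|a_j|\lesssim1+|V_j|+N^{-\varepsilon/2}\mathsf U$. Inserting this in (3.8) gives $\mathsf U\lesssim1+N^{-\varepsilon/2}\mathsf U$. Thus $\mathsf U\lesssim1$.

Now (3.2) gives the assertion about pairs, and Lemma 3 gives the remaining bound on $a_i$. For unpaired $i$, insert (3.6) and (3.7) in Faxén's laws. Use $H_j\succ1$ for paired $j$, together with
$$\kappa_{ij}^2\kappa_{jl}^2\le\kappa_{ij}^3\kappa_{jl}+\kappa_{ij}\kappa_{jl}^3,\qquad \sum_l\kappa_{jl}\lesssim1.$$
This yields (3.4) and (3.5). For paired $i$, both estimates hold because some $\kappa_{ij}\gtrsim N^{-\varepsilon}$. ∎

## 4. One collision

A *collision* begins when two centres reach distance $3R$, and ends when they return to that distance. For relative position $x$ and relative velocity $v$, the *impact vector* is
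$$\beta=\frac{x-(x\cdot v)v/|v|^2}{R}.$$

**Lemma 5.** *There is a map $v^+(v,\beta)$, defined for $v\ne0$ and $|\beta|\ge1/(2K)$, with local Lipschitz constant $C_K(1+|v|)$. It satisfies $|v|/K\lesssim|v^+|\lesssim|v|$, and $v^+=v$ for $|\beta|\ge2$.*

*Suppose a collision begins with $|v|\succ1$, $|\beta|\ge1/(2K)$ and spins $|\omega_i|\prec N^{-2/3}$. As long as Lemma 4 applies:*

* *the collision lasts a time $\prec R$;*
* *speeds and spins are bounded by a constant times one plus the incoming speeds;*
* *$V_1+V_2$ changes by $\prec R$;*
* *the final relative velocity is $v^+$, up to an error $\prec N^{-2/3}$.*

*Proof.* By (3.3), $V_1+V_2$ has derivative $O(L)$. The difference $\omega_1-\omega_2$ obeys a dissipative equation with forcing $O(L)$.

For the remaining variables, measure length in units of $R$, velocity in units of the incoming $|v|$, and time $s$ in units of $\mu=R/|v|$. Write $o_*$ for any error $\prec N^{-2/3}$ on a fixed bounded $s$-interval. With $\omega=\omega_1+\omega_2$, (3.3) gives
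$$x'=v,\qquad v'=-\frac{\mu A(h)}{3\pi}(v\cdot n)n-\frac{\mu\Lambda}3\varsigma+o_*,\qquad \omega'=\frac56\mu\Lambda\,n\times\varsigma+o_* .$$
The singular terms decrease $|v|^2/4+|\omega|^2/10$. So $v$ and $\omega$ are bounded.

Put
$$q=\mu\Lambda/2,\qquad Q=\int_0^sq,\qquad p=h'-q,\qquad J=x\times v.$$
The function $A/(3\pi)-1/(2h)$ is integrable in $h$. Integrating the radial equation therefore gives
$$p=p_0+\int_0^s\frac{|J|^2}{(2+h)^3}+o_*,\qquad h=1+\int_0^sp+Q, \tag{4.1}$$
where $p_0=-\sqrt{1-|\beta|^2/9}$ and $|J_0|=|\beta|$. In particular, $q=h'-p$ is bounded.

Since $qh\lesssim\mu$, we have $J'=-\frac43q\,n\times\varsigma+o_*$. Hence $\omega=\frac54(J_0-J)+o_*$. Also,
$$n\times\varsigma=J/|x|-P\omega,\qquad n'=J\times n/|x|^2 .$$
Gronwall's lemma, applied to $J_0\cdot n$ and the part of $J$ orthogonal to $J_0$, shows that both are $o_*$. Thus $J'=-\frac73q(J-\frac57J_0)+o_*$, and
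$$J=\Big(\frac57+\frac27e^{-7Q/3}\Big)J_0+o_*. \tag{4.2}$$
By (4.1) and (4.2), $p\ge p_0+c|\beta|^2s-|o_*|$ during the collision. So $h$ returns to 1 at a time $s\lesssim K^2$.

The function $Q$ is increasing, $h$ is positive, and $Q'\le\mu\log(1/\mu)$ when $h\ge\mu$. Considering the last time at which $h\le\mu$, we obtain Skorokhod's reflection formula:
$$Q(s)=\max_{s'\le s}\Big(1+\int_0^{s'}p\Big)_-+o_*. \tag{4.3}$$

Without their errors, (4.1)–(4.3) and the equation for $n$ form a Volterra system that is Lipschitz in the supremum norm. By Gronwall's lemma, the true solution is within $o_*$ of its solution.

In the limit system, the velocity $pn+J\times n/|x|$ is constant whenever $h>0$. For $|\beta|\ge2$ the motion is free. For $|\beta|<2$ there is one contact interval, which ends when $p=0$. Let $v^+$ be the final velocity, restored to the original units.

At the true exit time, $h=1$ and $p\ge0$. For $|\beta|<2$ this places the limit solution on its outgoing branch, and proves the error bound. Lipschitz dependence follows from Gronwall's lemma, since $p_0$ is Lipschitz for $|\beta|\le5/2$. The lower bound on $|v^+|$ follows from (4.2). ∎

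## 5. A regularised system

For an index set $I$ and *defects* $r_i$, consider
$$\dot X_i=V_i,\qquad\dot V_i=g-a_i,\qquad a_i+\frac1N\sum_{j\in I\setminus\{i\}}\Phi_\rho(X_{ij})a_j=V_i+r_i\qquad(i\in I). \tag{5.1}$$
The prefix $\delta$ denotes the difference between two solutions.

**Lemma 6.** *Take two solutions of (5.1) with $|X_i-Y_i|\le\rho$, one of which satisfies $|a_i|\lesssim\nu_i$. Then*
$$|\delta a_i|\lesssim|\delta Z_i|+|\delta r_i|+\sum_j\big(m_{ij}\nu_j|\delta Z_j|+k_{ij}|\delta r_j|\big). \tag{5.2}$$
*Put $d_i=\sup_t|\delta Z_i|+\int|\delta a_i|\,dt$. In the $\ell^p$ norms with weights $\nu_i$, for $1\le p\le\infty$,*
$$\|d\|_p\lesssim\Big\||\delta Z_i(0)|+\int\Big(|\delta r_i|+\sum_jk_{ij}|\delta r_j|\Big)dt\Big\|_p. \tag{5.3}$$
*For each $i$ and each time $t'$,*
$$d_i\lesssim|\delta Z_i(t')|+\int|\delta r_i|\,dt+\sum_{j\ne i}\int\big(m_{ij}\nu_j|\delta Z_j|+k_{ij}|\delta a_j|\big)dt. \tag{5.4}$$
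*The last sum is $\prec(\bar Md)_i$.*

*Proof.* Subtract the algebraic systems, and apply Lemma 2 and (3.1). This gives (5.2). By (2.3) and Schur's test, $(m_{ij}\nu_j)$ is bounded on the weighted spaces. Gronwall's lemma gives (5.3). For (5.4), subtract only the $i$-th equations, and apply Gronwall's lemma from $t'$ in both directions. ∎

The weights are irrelevant in estimates written with $\prec$.

Let $(\tilde Z_i,\tilde a_i)$ solve (5.1) for all $N$ particles, with zero defects and data $z_i$. By Lemma 1, $(\bar Z_i,\bar a_i)$ solves it with defects $O(N^{-1/2+\varepsilon/2})$. Lemma 6 and continuity give
$$|\tilde Z_i-\bar Z_i|+|\tilde a_i-\bar a_i|\lesssim N^{-1/2+\varepsilon/2}\ll\rho. \tag{5.5}$$

Suppose two data sets in $\mathcal G_0$ differ in at most four entries, with maximal difference $\sigma$. Then all $|\delta\tilde Z_i|\lesssim\sigma$. Use (5.3) with $p=1$, followed by (5.4) and $m_{ij}\lesssim N^{-2\varepsilon}$. This gives
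$$|\delta\tilde Z_i(t)|\lesssim|\delta\tilde Z_i(t')|+N^{-\varepsilon}\sigma\qquad\text{for all }i,t,t'. \tag{5.6}$$

**Test paths.** For a pair of indices $c$, solve the regularised system without $c$. Its field $U^c=N^{-1}\sum_{j\notin c}\Phi_\rho(\cdot-X_j)a_j$ does not depend on $z_c=(z_i)_{i\in c}$. It has Lipschitz constant $O(1)$, and $|U^c-u|\ll\rho$.

A *$c$-test path* solves $\dot x=v$, $\dot v=g-v+U^c(t,x)$ on $[0,T]$. It stays within $\rho$ of the characteristic through any one of its states.

Put $D_{ij}=|z_i-z_j|$. If all $D_{ij}\succ N^{-1/3}$, then (2.1) and Lemma 6 give:

> **(5.7)** Removing $c$ changes every other regularised particle by $d_j\prec N^{-2/3}$. For $i\in c$, the path $\tilde Z_i$ stays within $\prec N^{-2/3}$ of the $c$-test path through any one of its states.

The limiting flow might focus two particles onto each other twice. The next lemma shows that fluctuations destroy such focusing. This is the only use of (A) or (B).

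**Lemma 7.** *There is $a_0>0$, independent of $K$ and $\varepsilon$, with the following property. Fix a time $s$ and states $\zeta_k=(x_k,v_k)$, $k=1,2$, with*
$$|x_1-x_2|\le\rho,\qquad|v_1-v_2|\ge N^{-a_0},\qquad|\zeta_1|^2+|\zeta_2|^2\le a_0\log N.$$
*Let $\Gamma_1,\Gamma_2$ be the $c$-test paths through these states at time $s$. The probability that they come within distance $\eta_3$ at a time $t$ with $|t-s|\ge c_0$ is $O(N^{-a_0})$.*

*Proof.* Let $y$ be the spatial difference of the two corresponding characteristics, and put $D=|\zeta_1-\zeta_2|$. An approach requires $|y(t)|\le3\rho$.

Under (B), Poincaré's inequality makes the Dirichlet problem for $\ddot y+\dot y=By$ between $s$ and $t$ coercive. So $|\dot y(s)|\lesssim\rho$, a contradiction.

Assume (A). The possible times $t$ lie in $O(1)$ intervals of length $O(\rho/D)$. Fix one such time $t_2$ in one interval, and a unit vector $e\perp\dot y(t_2)$. An approach in that interval implies
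$$|F|\lesssim\eta_3+\rho^2/D\lesssim\eta_3,\qquad F:=e\cdot(x_{\Gamma_1}-x_{\Gamma_2})(t_2).$$
We construct many particles, each of which can increase $F$ by $\gtrsim1/N$.

*Response to a change of field.* By Duhamel's formula, changing $U^c$ by $\delta U$ changes $e\cdot x_{\Gamma_k}(t_2)$ by
$$\int\psi_k(t)\cdot\delta U(t,x_{\Gamma_k}(t))\,dt,$$
integrated over the interval between $s$ and $t_2$. The adjoint solution $\psi_k$ is uniformly Lipschitz, and $\psi_k(t)=|t_2-t|\,(e+O(|t_2-t|))$.

Fix $t_*$ in this interval, at a small constant distance from $t_2$. Then $\psi_1(t_*)\cdot e\gtrsim1$. The component of $y(t_*)$ orthogonal to $e$ has size $\gtrsim D$.

*Two sets of initial states.* Put $\mu=N^{-\gamma/200}$ and $w=C_1(1+|\zeta_1|+|\zeta_2|)$, with $C_1$ large. Choose a unit vector $e'\perp e$. Consider characteristics whose state at $t_*$, relative to the first characteristic, lies within $\mu^2$ of $(2\mu e',we)$. Let $A_0$ be the set of their initial states. Define $A_1$ in the same way with $(\mu e',we)$. By (A),
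$$N^{-Ca_0}\mu^{12}\lesssim f_0(A_k)\lesssim\mu^{12}.$$

Since $u$ is bounded, the position of such a characteristic relative to the first one is
$$we\,(1-\exp(t_*-t))+O(\mu+|t-t_*|^2).$$
For large $C_1$ and small $a_0$, its distance from $\Gamma_1$ is $\gtrsim\mu+w|t-t_*|$, and its distance from $\Gamma_2$ is $\gtrsim D$.

*Moving one particle from $A_0$ to $A_1$.* Assume both configurations satisfy the following three conditions:

* the bounds of $\mathcal G_0$ hold;
* all $D_{ij}\ge N^{-2/5}$;
* $\sum_j\bar M(\Gamma_k,j)^2\lesssim1/(N\mu)$ for $k=1,2$.

The direct effect of the moved particle on $\Gamma_2$ is $\prec\mu/(ND^2)=o(1/N)$. For $\Gamma_1$, substitute $t=t_*+\mu r/w$. By homogeneity,
$$\int_{\mathbb R}[\Phi(e'+re)-\Phi(2e'+re)]\,dr=2\log2\;\Phi(e).$$
So the direct effect is
$$\frac{2\log2}N\,\psi_1(t_*)\cdot\Phi(e)\big(e+O(C_1^{-1})\big)+o(1/N)\gtrsim\frac1N.$$

On every other particle, the integrated change of defect is $\prec\min(\mu\bar M,N^{-3/5})$. Here $\bar M$ is summed over the two paths of the moved particle. By (2.4) and (5.3), $\|d\|_2\prec\mu N^{-1/2}$. By Cauchy–Schwarz, the indirect effect on $F$ is $\prec\mu^{1/2}/N=o(1/N)$. Thus $F$ increases by $\gtrsim1/N$.

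*Anticoncentration.* We use the chain argument familiar from the Erdős–Littlewood–Offord inequality. Condition on the set of the $n$ labels lying in $A_0\cup A_1$, and on all other data. For each of these labels, sample one state from $f_0$ conditioned on $A_0$ and one from $f_0$ conditioned on $A_1$. Let $F_j$ be the value of $F$ when the first $j$ labels use their $A_1$ state.

By symmetry, $F$ has the law of $F_J$ for an independent binomial variable $J$. With overwhelming probability, its variance is $\gtrsim N^{1-Ca_0}\mu^{12}$.

The values $j$ with $\mathbb P(J=j)\ge N^{-2}$ form an interval carrying mass $1-O(1/N)$. We check the three conditions simultaneously on this interval.

* The first fails with probability $O(N^2N^{-10})$.
* The second fails with probability $O(N^{-2/5+Ca_0})$, by a union bound over all samples.
* In the third, the $n\lesssim N\mu^{12}$ selected labels contribute $O(1/N)$. The others contribute at most $L^C/N$ in expectation. It therefore fails with probability $O(L^C\mu)$.

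Outside these events, only $O(N\eta_3)$ values of $j$ in the interval have $|F_j|\lesssim\eta_3$. Their total probability is $\lesssim N^{-\gamma/16+Ca_0}\mu^{-6}$. Since $1/16>6/200$, a small $a_0$ completes the proof. ∎

Define
$$\lambda_{ij}=1+N\,b(\tilde Z_i,\tilde Z_j),\qquad\lambda_i=\min_{j\ne i}\lambda_{ij},\qquad q_{ij}=\lambda_{ij}^{-2}D_{ij}^{-4}.$$

**Lemma 8.** *The following hold on an event $\mathcal G\subset\mathcal G_0$ of probability $1-o(1)$.*

* **(G1)** *All $D_{ij}\ge N^{-1/3-\varepsilon}$.*
* **(G2)** *Summing over distinct indices,*
$$\sum q_{ij}\le N^\varepsilon,\qquad\sum q_{ij}q_{jl}\le N^{-1+\varepsilon},\qquad\sum q_{ij}q_{jl}q_{ln}\le N^{-2+\varepsilon}.$$
* **(G3)** *If $|\tilde X_{ij}(t)|\le N^{-1+\sqrt\varepsilon}$, then $t\ge N^{-1/4}$, and $|\tilde X_{ij}(t')|\ge\eta_3/2$ whenever $|t'-t|\ge2c_0$.*

*Proof.* A union bound gives (G1).

For (G2), take distinct $i_0,\dots,i_n$ with $n\le3$, and times $t_1,\dots,t_n$. Fix all data except $z_{i_1},\dots,z_{i_n}$. By (5.6), the map from these data to
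$$\big(\tilde Z_{i_k}(t_k)-\tilde Z_{i_{k-1}}(t_k)\big)_{k\le n}$$
has a Lipschitz inverse on its image of $\mathcal G_0$. So this vector has a bounded density on that event.

Sample times as in (2.2). The probability that every edge $k$ has $b\le s_k$ and $D\approx d_k$ is then $\lesssim\prod s_k^2d_k^4$. Dyadic summation gives $\mathbb E\prod q\le L^CN^{-2n}$ on $\mathcal G_0\cap$(G1). Markov's inequality gives (G2).

For (G3), condition on the data outside $c=\{i,j\}$. By (5.6), $\tilde Z_c(s)$ has a Gaussian-bounded density on $\mathcal G_0$. Sample time with step $N^{-1+\sqrt\varepsilon}/L$, and apply (5.7) and Lemma 7. The states excluded from that lemma have polynomially small Gaussian weight. So the expected number of violating pairs is at most $L^CN^{2\sqrt\varepsilon}(N^{-1/4}+N^{-a_1})$, with $a_1>0$ independent of $\varepsilon$. ∎

By (G2), a pair with $\lambda_{ij}\prec1$ has $D_{ij}\succ1$. There are $\prec1$ such pairs, and they are disjoint.

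## 6. The exact dynamics while collisions are regular

A particle is *deflected* after its first collision begins. A collision of the pair $c$ beginning at $t_c$ has *readout time* $s\in\ell\mathbb Z$, defined by $\ell\le t_c-s<2\ell$.

From the state $Z_c(s)=(x_1,v_1,x_2,v_2)$, compute $\beta$ and $v^+$. The two *predicted paths* are the $c$-test paths through
$$\big(x_1,\tfrac12(v_1+v_2\pm v^+)\big)\quad\text{at time }s.$$

Order collisions by their starting times, breaking ties by labels. Call a collision *regular* if the following hold for both predicted paths $\Gamma$.

* **(R1)** $|\beta|\ge1/K$.
* **(R2)** $N\,b(\Gamma,\tilde Z_j)^2D(\Gamma,\tilde Z_j)^4\ge N^{-\varepsilon}$ for all $j\notin c$.
* **(R3)** $\lambda_{jl}^2\,(b(\Gamma,\tilde Z_j)+\rho)^2(D(\Gamma,\tilde Z_j)+\rho)^4\ge N^{-\varepsilon}$ for all distinct $j,l\notin c$ that are undeflected at time $s$.
* **(R4)** $b(\Gamma,\Gamma')\ge N^{-\varepsilon}$ for all predicted paths $\Gamma'$ of earlier collisions.
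* **(R5)** The two predicted paths are at least $\eta_3/2$ apart for $t\ge s+c_0$.

Let $\tau$ be the minimum of $T$, the time of the $K$-th collision, and the time of the first irregular collision.

**Proposition 9.** *On $\mathcal G$, the following hold up to time $\tau$.*

**(a)** *Lemma 4 applies. Every collision involves two previously undeflected particles with $\lambda_{ij}\prec1$.*

**(b)** *While $i$ is undeflected,*
$$|Z_i-\tilde Z_i|\prec\min\big(N^{-2/3},\lambda_i^{1/2}/N\big),\qquad|\omega_i|\prec N^{-2/3}.$$
*In particular, $N|X_{ij}|\succ\lambda_{ij}$ while $i$ and $j$ are undeflected.*

**(c)** *Let a pair with $\lambda_{ij}\prec1$ be undeflected at time $s$, with $x\cdot v<0$, $|x|\le\frac52\ell|v|$ and $|\beta|\le4$. Until its collision or time $s+3\ell$, whichever comes first, $v$ and $\beta$ change by $\prec\ell$.*

*If also $|\beta|\ge2/(3K)$, its positions subsequently stay within $\prec\ell$ of the paths predicted at time $s$. The same holds for its velocities once the encounter is over, in particular after $s+3\ell$.*

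*Proof.* We use a continuity argument. Assume on $[0,t]$ that:

* the hypotheses of Lemma 4 hold;
* undeflected states are within $\rho$ of $\bar Z_i$;
* deflected particles follow their predicted paths within $N^{-0.55}$, apart from their velocities during the collision.

These assumptions hold initially by (G3). We improve each of them. We also use induction over the fewer than $K$ earlier collisions, which affects only the constants in $\prec$.

*Step 1: defects.* Let $I$ be the set of particles undeflected at time $t$. For $i\in I$ put
$$n_i=\frac1N\Big(1+\sum_{j\in I\setminus\{i\}\text{ near }i}\frac1{D_{ij}}+\sum_{j\notin I}\Big[\frac1{D_{ij}}+\frac1{D(\Gamma_j,\tilde Z_i)}\Big]\Big).$$
Restricted to $I$, both the exact and the regularised solution solve (5.1). We claim that their defects satisfy
$$\int|r_i|\,dt\prec n_i+(\bar Mn)_i. \tag{6.1}$$
By (2.1), the terms involving near or removed particles contribute $\prec n_i$. Also,
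$$\int H_j\,dt\lesssim\int\sum_l\kappa_{jl}^2\,dt\prec n_j.$$
Inserting these bounds in (3.4) proves (6.1). Similarly, (3.5) gives $|\omega_i|\prec n_i$.

*Step 2: size of the defects.* Choose $j$ with $\lambda_{ij}=\lambda_i$. By (G2),
$$D_{ij}^{-4}\prec\lambda_i^2,\qquad q_{il}\prec\lambda_i^2/N\quad(l\ne j).$$
Since $\bar M_{il}^4\lesssim\min(N^{-2}D_{il}^{-4},\,q_{il}/N)$, we get $\bar M_{il}^2\prec\lambda_i/N$ for every $l$. Then (2.4) gives
$$\sum_l\bar M_{il}^2\prec\lambda_i/N. \tag{6.2}$$
For near $l$, we have $1/(ND_{il})\prec N^{-1/2}\bar M_{il}\prec\lambda_i^{1/2}/N$.

Next let $l\notin I$, with collision partner $l'$. We claim that
$$D_{il}^{-1}+D(\Gamma_l,\tilde Z_i)^{-1}\prec\lambda_i^{1/3}.$$
If $j\in I$, use (G2) on the chain $j,i,l,l'$, together with (R3) and $b\le D$. If $j\notin I$, then (G2) gives $\lambda_i\succ N^{1/2}$, while (G2) and (R2) bound both reciprocals by $\prec N^{1/6}$. This proves the claim, and so $n_i\prec\lambda_i^{1/2}/N$.

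By (G1) and (R2), $\|n\|_\infty\prec N^{-2/3}$. Also $\|n\|_2\prec N^{-1/2}$. For the near terms, this follows from $\sum_{i,l}\bar M_{il}^2\prec\sum q_{il}\prec1$. For each removed path, it follows from $\sum_iD^{-2}\prec N$, a consequence of Lemma 1.

Now (5.3) gives $\|d\|_\infty\prec N^{-2/3}$ and $\|d\|_2\prec N^{-1/2}$. By (5.4) and (6.2),
$$d_i+\int|r_i|\,dt\prec n_i+\big(\bar M(n+d)\big)_i\prec\lambda_i^{1/2}/N. \tag{6.3}$$
Therefore $\lambda_{ij}\prec1+N|X_{ij}|+\lambda_{ij}^{1/2}$, which completes (b).

*Step 3: an encounter.* For the pair in (c), we have $|v|\succ1$. By (6.3) and the Lipschitz bound on the regularised field,
$$\dot v=-v+E,\qquad\int|E|\,dt\prec N^{-1}+\ell^2\lesssim N^{-1}$$
on the interval in question. Thus $x\times v$ changes by $\prec\ell R$, and $\beta$ changes by $\prec\ell$.

If the pair collides, apply Lemma 5. If it passes without colliding, then $|\beta|>2$ and $v^+=v$. In both cases, the outgoing states agree with the prediction up to $\prec\ell$.

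After the exit, $|x|^2$ is convex as long as $|x|\ll|v|^2/L$. Together with the choice of $c_0$, this shows that the pair separates until time $s+3c_0$. A later return is excluded by (R5) if it collided, and by (G3) otherwise.

Outside the collision, compare (3.4) with the equation of a $c$-test path. Each near or deflected particle contributes an integrated error $\prec N^{-2/3}$, by (2.1), (G1), (R2) and (R4). The other particles contribute $\prec N^{-2/3}$ in total, by (2.4), Step 2 and (5.7). Gronwall's lemma gives (c).

*Step 4: closing the argument.* By (c), (R2) and (R4), a deflected particle stays at distance $\succ N^{-1/2}$ from all particles except its partner. So it has no second collision.

By (b), undeflected particles within distance $2N^{-1+\varepsilon}$ have $\lambda_{ij}\prec1$. Such pairs are disjoint, and there are $\prec1$ of them. All speeds and spins are $O(\log N)$. By (G3), readout times are positive, and each readout state satisfies the first hypotheses of (c). Every continuity assumption has thus been improved. ∎

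## 7. Stability below the particle radius

A path has $N$ possible targets. To show that it misses them all, we must locate it to precision $o(N^{-1/2})$. This requires the incoming state to precision $o(RN^{-1/2})$.

**Proposition 10.** *Let two data sets in $\mathcal G$ differ in at most four entries, with maximal difference $\sigma\prec1/N$. Suppose a pair $c$ collides in both solutions, no later than the respective times $\tau$, with the same readout time $s$. Put*
$$\eta=\eta_0+N^{1/2}\sigma+N\max_j|\delta z_j|,$$
*where the maximum runs over particles deflected before $s$ in either solution. If $\eta\prec N^{-1/2}$, then*
$$|\delta z_c|\lesssim|\delta Z_c(s)|+N^{C\varepsilon}\eta/N .$$

*Proof.* The regularised solutions differ by $O(\sigma)$. So their values of $\lambda_{ij}$ are comparable in the sense of $\prec$.

Using the first solution, put $S=\{i:\lambda_i\le N^\gamma\}$, and let $I$ be its complement. By (G2), $|S|\prec N^{2\gamma}$. Each $i\in S$ has a unique *partner* $i'$ with $\lambda_{ii'}\le N^\gamma$, and $D_{ii'}\succ N^{-\gamma/2}$.

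Work on $[0,t]$ with $t\le s$. Let $\mathcal D\subset S$ be the set of particles deflected before $t$ in either solution.

*Step 1: interaction strengths.* For distinct non-partners, let $M_{ij}$ be the sum over both solutions of
$$\sup\kappa_{ij}+N\int\kappa_{ij}^2\,dt.$$
Set all other entries to zero. By Proposition 9 and (2.1), the undeflected portions contribute $\prec1/(\lambda_{ij}D_{ij})$. The deflected portions contribute $\prec1/(NbD)$, evaluated on the predicted paths. We obtain
$$M_{ij}\prec N^{-\gamma/2},\qquad\sum_jM_{ij}\prec1,\qquad\sum_{i,j}M_{ij}^2\prec1, \tag{7.1}$$
$$\sum_jM_{ij}^2\prec\lambda_i^2/N\quad(i\in S),\qquad M_{ij}\prec\lambda_i\lambda_j/N\quad(i,j\in S). \tag{7.2}$$

For the undeflected portions, the first bound follows from $M_{ij}^4\prec\lambda_{ij}^{-2}q_{ij}$. The second then follows from (2.4). The last three follow from $M_{ij}^2\prec q_{ij}$ and the three sums in (G2), respectively. For the deflected portions, use (R2) and (2.4), and use (R3) and (R4) for the last bound.

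Let $\mathsf h_i$ be $N^{-1}1_S(i)$ plus the sum of $\int H_i\,dt$ over both solutions. Non-partners contribute at most $N^{-1}\sum_jM_{ij}^2$. For partners, $\int\kappa_{ii'}\,dt\prec N^{-1+\gamma/2}$. Hence
$$\|\mathsf h\|_{\ell^2(I)}\prec N^{-1-\gamma/4}=N^{-1/2}\eta_0,\qquad\max_S\mathsf h_i\prec N^{-1+\gamma/2}. \tag{7.3}$$
Apart from partner terms, (3.4) and the spin bound in Proposition 9 give
$$\int|r_i^0|\,dt\prec\mathsf h_i+(M\mathsf h)_i+N^{-5/3}. \tag{7.4}$$

*Step 2: propagation of differences.* Put
$$\mathsf x_i=\sup|\delta X_i|+\int|\delta V_i|\,dt,\qquad\mathsf d_i=\mathsf x_i+\int|\delta a_i|\,dt+\mathsf h_i.$$
Assume for now that
$$\mathsf x_i\prec\eta\qquad(i\in\mathcal D). \tag{7.5}$$
On $S\setminus\mathcal D$, Proposition 9(b) gives $\mathsf x_i\prec N^{-1+\gamma/2}$. Let
$$\mathsf A=\|\mathsf d\|_{\ell^2(I)},\qquad\mathsf B=\max_{S\setminus\mathcal D}\mathsf d_i,\qquad\mathsf C=\max_{\mathcal D}\mathsf d_i.$$

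Both $\Phi$ and $\Phi_\rho$ satisfy $|\Phi(x)-\Phi(y)|\lesssim|x-y|(|x|^{-2}+|y|^{-2})$. So the integrated difference of a non-partner interaction is $\prec M_{ij}(\mathsf x_i+\mathsf d_j)$.

Apply (5.3) on $I$. The defects consist of $r_i^0$, the near terms involving $\Phi-\Phi_\rho$, and the interactions with $S$. For particles in $S$, subtract the two equations (3.4) directly. Using (7.1)–(7.4), we get
$$\begin{aligned}
\mathsf A&\prec N^{-1/2}\eta+N^{-\gamma/2}\mathsf A+N^{3\gamma-1/2}\mathsf B+N^{-1/2}\mathsf C,\\
\mathsf B&\prec N^{-1+\gamma/2}+N^{\gamma-1/2}\mathsf A+N^{4\gamma-1}(\mathsf B+\mathsf C),\\
\mathsf C&\prec\eta+N^{-1/2}\mathsf A+N^{4\gamma-1}(\mathsf B+\mathsf C).
\end{aligned}$$
Thus $\mathsf A\prec N^{-1/2}\eta$, $\mathsf B\prec N^{-1+\gamma/2}$ and $\mathsf C\prec\eta$.

Now let $c'$ be a pair outside $\mathcal D$ with $\lambda\prec1$, whose distance is $\succ\ell$ on $[0,t]$ in both solutions. For $i\in c'$, (7.2) gives
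$$(M\mathsf d)_i\prec N^{-1/2}\mathsf A+N^{3\gamma-1}\mathsf B+\mathsf C/N\prec\eta/N.$$
Also $\int H_i\,dt\prec N^{-2}+R^3\ell^{-2}\lesssim N^{-9/5}$. So $\int|r_i^0|\,dt\prec\eta/N$, including the partner terms.

Subtract the two equations for $c'$. The coefficient of the partner's $\delta a$ is $o(1)$, and can be absorbed. The coefficient of $|\delta Z_{c'}|$ has time integral $O(1)$, independently of $K$. Indeed, far unpaired undeflected particles are handled by (2.3). The partner contributes $\prec1/(N\ell)$, and the remaining particles contribute $\prec N^{-1/2}$. Gronwall's lemma yields
$$|\delta Z_{c'}(t_1)|\lesssim|\delta Z_{c'}(t_2)|+N^{C\varepsilon}\eta/N\qquad(t_1,t_2\le t). \tag{7.6}$$

*Step 3: proof of (7.5).* At most $2K$ pairs collide before $s$ in at least one solution. Assign to each its earlier readout time $s'$, and argue by induction in the order of these times.

Such a pair $c'$ is at distance $\succ\ell$ on $[0,s']$. Near the collision this follows from the choice of $c_0$, and at earlier times from (G3). By Proposition 9(b), it holds in both solutions.

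The induction hypothesis allows us to use (7.6) on $[0,s']$. Since $|\delta z_{c'}|\lesssim\eta/N$, we get $|\delta Z_{c'}(s')|\prec\eta/N$. So the impact vectors, and hence the predicted outgoing states, differ by $\prec\eta$. The two fields $U^{c'}$ differ by $\prec1/N$.

Apply Proposition 9(c) at time $s'$ to both solutions. It applies even if the pair collides in only one of them. Since $\ell\le\eta$, it gives (7.5) for $c'$ up to time $s$.

Finally, apply (7.6) to $c$ with $t_1=0$ and $t_2=s$. ∎

## 8. Proof of the theorem

Let $E(c,s)$ be the event that $\mathcal G$ holds and $c$ collides at a time at most $\tau$, with readout time $s$.

### Readout states determine initial states

Fix all data outside the pairs mentioned below.

1. On $E(c,s)$, knowing $Z_c(s)$ to precision $\eta_1/N$ determines $z_c$ to precision $O(\eta_1/N)$.
2. Suppose in addition that a disjoint pair $c'$ is undeflected at $s$. Knowing also $\tilde Z_{c'}(t)$ to precision $\eta_1/N$, at a given time $t$, determines $(z_c,z_{c'})$ to precision $O(\eta_1/N)$.
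3. On $E(c,s)\cap E(c',s')$ with $c\ne c'$ and $s\le s'$, knowing the two readouts to precisions $\eta_1/N$ and $\eta_2/N$ determines $z_c$ and $z_{c'}$ to those precisions, up to constants.

To prove these statements, compare two data sets with the same information. Proposition 9(b) and (5.6) give $\sigma\prec1/N$. Particles deflected before $s$ have identical data. So Proposition 10 gives
$$|\delta z_c|\lesssim\eta_1/N+N^{-1/2+C\varepsilon}\sigma .$$
This proves 1. Combined with (5.6), it proves 2.

For 3, apply Proposition 10 also to $c'$, now with $\eta\prec\eta_1+N^{1/2}\sigma$. This gives $\sigma\lesssim\eta_2/N$. The display then gives the required bound for $c$.

### The distribution of collisions

Define a measure on readout times and pair states by
$$\mathfrak m=R^{-2}\sum_{s\in\ell\mathbb Z\cap[0,T]}\delta_s\otimes 1_{\{|x|\le3\ell|v|,\ |\beta|\le4\}}\,e^{-(|\zeta_1|^2+|\zeta_2|^2)/C}\,d\zeta_1d\zeta_2 .$$
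For fixed $v$, the allowed relative positions have volume $O(R^2\ell|v|)$. So $\mathfrak m$ has mass $O(1)$.

Partition pair states into cubes of side $\eta_1/N$. By statement 1, conditionally on the other data,
$$\mathbb P\big(E(c,s),\ Z_c(s)\in Q\big)\lesssim R^2\,\mathfrak m(\{s\}\times Q) \tag{8.1}$$
for every cube $Q$. Statements 2 and 3 give the corresponding product bounds for two pairs. On a cube containing a readout that satisfies (R1), the predicted paths vary by $\prec\eta_1$. On the larger cubes in statement 3, they vary by $\prec\eta_2$.

For fixed $s$ and $\zeta_1-\zeta_2$, each outgoing state is a translate of $\zeta_1$. The test flow has constant Jacobian. Hence:

> **(8.2)** Under $\mathfrak m$, restricted to $|\beta|\ge1/(2K)$, the initial state $\Gamma(0)$ of either predicted path has bounded density. The same holds for the characteristic through the outgoing state.

Sum (8.1) over cubes, times and pairs. Since $N^2R^2\lesssim1$, the expected number of collisions up to $\tau$ on $\mathcal G$ is $O(1)$, **independently of $K$**. So stopping at the $K$-th collision has probability $O(1/K)$.

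We now bound the expected number of collisions violating each regularity condition. For (R2)–(R5), we may assume (R1).

**(R1).** The set $|\beta|\le2/K$ has $\mathfrak m$-measure $O(K^{-2})$.

**(R2).** By (5.7), we may replace $\tilde Z_j$ by its counterpart in the system without $c$, which is fixed by the conditioning. This replacement and the variation within a cube both cost less than $\eta_2$. Use (8.2) and the volume bound (2.2), dyadically in $D$. For each $j$, the resulting measure is at most $L^C(N^{-1-\varepsilon}+\eta_2^2)$. The range $D\le N^{-1/4}$ contributes only $O(N^{-3/2})$. The sum over $j$ tends to zero.

**(R3).** Fix $j,l$ and a dyadic size $\lambda$ for $\lambda_{jl}$. Sample time with step $\lambda/(NL)$. At one sampled time, $|\tilde X_{jl}|\lesssim\lambda/N$. The Gaussian volume of these pair states, summed over the sampled times, is at most $L^C(\lambda/N)^2$.

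The terms $\rho$ in (R3) allow us to replace both paths by the characteristics through the observed states. By (8.2) and (2.2), the violating readouts have measure at most $L^CN^{-\varepsilon}\lambda^{-2}$. Apply statement 2 and sum over $c,j,l,\lambda$. The result is $O(L^CN^{-\varepsilon})$.

**(R4).** Again replace the predicted paths by characteristics. Statement 3, (8.2) and (2.2) give $O(L^CN^{-2\varepsilon})$.

**(R5).** If one state in a cube violates (R5), then every state in that cube predicts a second approach within $\eta_3$. Use (8.1), average over the other data, and apply Lemma 7. The outgoing states excluded from that lemma have $\mathfrak m$-measure $o(1)$. The total is therefore $o(1)$.

Altogether,
$$\mathbb P\big(\mathcal G\cap\{\tau=T\}\big)\ge1-C/K-o(1).$$

### Conclusion

Choose $K$ with $C/K<\alpha$. On the event above, at most $2K$ particles are deflected before $T$. By Proposition 9 and (5.5), all others stay within $\rho$ of their characteristics, and all speeds are at most $L$. This proves the first assertion for small $\varepsilon$, and hence for all $\varepsilon$.

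Let $\bar f_N=N^{-1}\sum\delta_{\bar Z_i}$. Then
$$\mathcal W_2(f_N,\bar f_N)^2\le\rho^2+CKL^2/N.$$
The characteristic flow is Lipschitz, so $\mathcal W_2(\bar f_N(t),f(t))\lesssim\mathcal W_2(f_N(0),f_0)$. Since $K$ is arbitrary and $\varepsilon$ can be decreased, the Wasserstein estimate follows.

Finally, the unpaired undeflected forces solve the algebraic system in (5.1) with defects $o(1)$, by (3.8). So (5.2) gives $\max|a_j-\bar a_j|=o(1)$ over these particles. The proof of (3.8) applies equally to $u_N(x)$ at distance at least $N^{-1/2}$ from all centres. Together with Lemma 1, it gives $u_N-u=o(1)$ uniformly at those points. ∎

## References

* [BDJ] D. Bresch, M. Duerinckx, P.-E. Jabin, *A duality method for mean-field limits with singular interactions*, arXiv preprint, 2024.
* [CH] K. Carrapatoso, M. Hillairet, *On the derivation of a Stokes–Brinkman problem from Stokes equations around a random array of moving spheres*, arXiv:1804.10498.
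* [DGR] L. Desvillettes, F. Golse, V. Ricci, *The mean-field limit for solid particles in a Navier–Stokes flow*, arXiv:math/0703125.
* [EH] M. Eden, R. M. Höfer, *Reactive flow around spherically evolving particles in critical and supercritical dilute regimes*, arXiv:2608.28489.
* [GOPR] L. Goudenège, C. Olivera, G. Planas, A. Richard, *Quantitative approximation of the Vlasov(–Fokker–Planck)–Navier–Stokes system by stochastic particle systems*, arXiv:2604.18871.
* [Gr] P. Grass, *Microscopic derivation of Vlasov equations with singular potentials*, arXiv:2105.06509.
* [HiS] M. Hillairet, L. Sabbagh, *Global solutions to coupled (Navier–)Stokes Newton systems in $\mathbb R^3$*, Asymptot. Anal. 132 (2023), 217–243.
* [HJ] M. Hauray, P.-E. Jabin, *Particles approximations of Vlasov equations with singular forces: propagation of chaos*, arXiv:1107.3821.
* [HK] M. Hillairet, T. Kelaï, *Justification of lubrication approximation: an application to fluid/solid interactions*, arXiv:1506.04690.
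* [HMS] R. M. Höfer, A. Mecherbet, R. Schubert, *Derivation of the monokinetic Vlasov–Stokes equations*, arXiv:2511.14612.
* [HS1] R. M. Höfer, R. Schubert, *Sedimentation of particles with very small inertia I*, arXiv:2302.04637.
* [HS2] R. M. Höfer, R. Schubert, *Sedimentation of particles with very small inertia II*, arXiv:2311.01891.
* [JO] D. J. Jeffrey, Y. Onishi, *Calculation of the resistance and mobility functions for two unequal rigid spheres in low-Reynolds-number flow*, J. Fluid Mech. 139 (1984), 261–290.
* [LP] D. Lazarovici, P. Pickl, *A mean field limit for the Vlasov–Poisson system*, arXiv:1502.04608.
* [LX] S. Li, L. Xiong, *A rigorous derivation of the Vlasov–Navier–Stokes model from multicomponent Boltzmann equations*, arXiv:2608.27864.
* [MMN] V. Maz'ya, A. Movchan, M. Nieves, *Mesoscale asymptotic approximations to solutions of mixed boundary value problems in perforated domains*, arXiv:1005.4351.
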